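\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Ktop}{\mathrm{K}^{\mathrm{top}}}
\newcommand{\cs}{\mathrm{C}^\ast}
\newcommand{\fk}[1]{\mathfrak{#1}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

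\title[The Baum--Connes conjecture from lifts]{The Baum--Connes conjecture from lifts to full crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an \'etale groupoid which is amenable at infinity, or a countable group which coarsely embeds into Hilbert space, satisfies the Baum--Connes conjecture with coefficients if and only if every K-theory class of every reduced crossed product lifts to the full crossed product. We also show that a torsion-free exact group satisfies the Kadison--Kaplansky conjecture whenever its reduced $\cs$-algebra satisfies the K\"unneth formula. Both results rest on a computation of the K-theory of the $\cs$-algebra generated by a universal completely positive bimodule map.
\end{abstract}

\maketitle

\section{Introduction}

Homological methods for the K-theory of an \'etale groupoid $G$ include the spectral sequence of Proietti and Yamashita \cite{PY22} and Miller's passage from isomorphisms in homology to isomorphisms in K-theory \cite{Miller}. What these methods compute is the topological K-theory $\Ktop_*(G;A)$. They reach the reduced crossed product only through the assembly map $\mu_{G,A}$, and $G$ satisfies the \emph{Baum--Connes conjecture with coefficients} \cite{BCH94,Tu99} if $\mu_{G,A}$ is bijective for every separable $G$-$\cs$-algebra $A$. The assembly map factors through the full crossed product:
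\[
\mu_{G,A}\colon\ \Ktop_*(G;A)\longrightarrow \K_*(G\ltimes A)\xrightarrow{\ \lambda_A\ }\K_*(G\ltimes_r A).
\]
The conjecture therefore forces $\lambda_A$ to be surjective, as is pointed out in \cite[Section 2]{Miller}. Let us say that $G$ has the \emph{K-lifting property} if $\lambda_A$ is surjective for every $A$. This property compares two completions of one $*$-algebra, and makes no reference to proper actions or to index theory. Our main result is that for a large class of groupoids, containing all exact groups, it is equivalent to the conjecture.

The conjecture with coefficients holds for groups and groupoids with the Haagerup property \cite{HK01,Tu99} and for hyperbolic groups \cite{Laf12}. It is false in general \cite{HLS02}, and counterexamples for groups without coefficients have recently been announced \cite{OAI26}. We know of no counterexample among the groupoids which are \emph{amenable at infinity}, meaning that they act amenably on a fibrewise compact space \cite{AD16}. For countable groups this condition is exactness \cite{Oza00}, and it is satisfied by all linear groups \cite{GHW05}. The assembly map is injective for exact groups \cite{Higson00}, for groups which coarsely embed into Hilbert space \cite{STY02}, and for \'etale groupoids which are strongly amenable at infinity \cite{BP24,Mao26}. The open problem in all these cases is surjectivity.

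\begin{thmx}[see Theorem \ref{criterion}]\label{thmA}
Let $G$ be a second countable Hausdorff \'etale groupoid which is amenable at infinity, or a countable group which coarsely embeds into Hilbert space. Then $G$ satisfies the Baum--Connes conjecture with coefficients if and only if
\[ \lambda_A\colon \K_*(G\ltimes A)\to \K_*(G\ltimes_r A) \]
is surjective for every separable $G$-$\cs$-algebra $A$.
\end{thmx}

Under amenability at infinity we obtain a dichotomy: either the conjecture holds with all coefficients, or there is an $A$ for which $\K_*(G\ltimes_r A)\neq 0$ and $\lambda_A=0$ (Corollary \ref{dichotomy}).

The closest classical notion is Cuntz's K-amenability \cite{Cuntz83}, which makes each $\lambda_A$ bijective. It fails for infinite groups with property (T), whose full $\cs$-algebras have K-theory classes that are not assembled. The K-lifting property allows for such classes, and it holds for hyperbolic groups with property (T) by \cite{Laf12}. Theorem \ref{thmA} says that once all classes lift, nothing outside the image of assembly survives in the reduced crossed product. One may also compare Lafforgue's method \cite{Laf02}, which combines a geometric theorem about assembly for Banach completions with an analytic comparison between these and the reduced completion. For the groups in Theorem \ref{thmA}, surjectivity of $\K_*(\ell^1(G,A))\to\K_*(G\ltimes_r A)$ for all $A$ suffices on its own.

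The reason behind Theorem \ref{thmA} is that reduced K-theory is itself the K-theory of a full crossed product, after a fixed change of coefficients. Repeating this change of coefficients leads to topological K-theory. We write $\otimes$ for the maximal tensor product over the unit space.

\begin{thmx}[see Corollary \ref{representability} and Theorem \ref{tower}]\label{thmB}
Let $G$ be a second countable Hausdorff \'etale groupoid which is amenable at infinity. There is a separable $G$-$\cs$-algebra $R\supseteq C_0(G^0)$ such that, for every separable $G$-$\cs$-algebra $A$, the sequence
\[
\K_*(G\ltimes A)\to \K_*(G\ltimes (A\otimes R))\to \K_*(G\ltimes (A\otimes R^{\otimes 2}))\to\cdots
\]
has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Its second term is naturally isomorphic to $\K_*(G\ltimes_r A)$, and this isomorphism identifies the first map with $\lambda_A$.
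\item Its direct limit is naturally isomorphic to $\Ktop_*(G;A)$.
\end{enumerate}
\end{thmx}

For a group $\Gamma$, the conjecture with coefficients has two well-known consequences of rather different natures. One is the K\"unneth formula for $C^*_r(\Gamma)$ \cite{CEO04}, and the other is a description of the range of the canonical trace \cite{Luck02}. Theorem \ref{thmB} allows us to derive the second directly from the first.

\begin{thmx}[see Theorem \ref{trace theorem} and Corollary \ref{KK corollary}]\label{thmC}
Let $\Gamma$ be a countable exact group such that $C^*_r(\Gamma)$ satisfies the K\"unneth formula. Then the canonical trace maps $\K_0(C^*_r(\Gamma))$ into the subring of $\mathbb Q$ generated by the numbers $1/|F|$ for finite subgroups $F\leq\Gamma$. If $\Gamma$ is torsion-free, the only idempotents in $C^*_r(\Gamma)$ are $0$ and $1$.
\end{thmx}

All of these results rest on a statement about arbitrary inclusions of $\cs$-algebras.

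\begin{thmx}[see Theorem \ref{cover theorem}]\label{thmD}
Let $B\subseteq D$ be $\cs$-algebras. Let $U(B,D)$ be the universal $\cs$-algebra generated by the image of a completely positive contraction on $D$ which is multiplicative on $B$. Then $B\to U(B,D)$ induces an isomorphism in K-theory.
\end{thmx}

The algebra $U(B,D)$ is a relative version, considered by Chatzinikolaou \cite{Cha22}, of the universal $\cs$-algebra of an operator system due to Kirchberg and Wassermann \cite{KW98}. The K-theory of free constructions over a subalgebra $B$ has been computed when there are conditional expectations onto $B$ or when $B$ is nuclear \cite{Tho03,FG20}. Neither assumption holds in our main example $C^*_r(\Gamma)\subseteq\Gamma\ltimes C(Y)$, where a non-amenable group $\Gamma$ acts amenably on a compact space $Y$. We instead use Higman's linearisation \cite{Higman40}, as in Waldhausen's work on free products of rings \cite{Wal78}, followed by a Hahn--Banach argument. The latter is modelled on matricial separation theorems \cite{EW97} and on positivity certificates for stable linear pencils \cite{Vol19}.

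The algebra $R$ is $U(C_0(G^0),C_0(Y))$ for a suitable $G$-space $Y$. It is a noncommutative version of the space $\Prob(Y)$ of probability measures, which Higson \cite{Higson00} used to prove injectivity. To return from $R$ to $\Prob(Y)$ we average over many tensor factors. Such averages commute asymptotically, a fact familiar from mean field limits in quantum statistical mechanics \cite{RW89}.

We do not settle the conjecture for exact groupoids, nor do we verify the K-lifting property for any new group. Remark \ref{what is left} describes the step that remains.

\section{Weakly contractible algebras and transformation groupoids}\label{prelim}

From now on $G$ is a second countable Hausdorff \'etale groupoid with locally compact unit space $X$. All $G$-$\cs$-algebras are separable, and all $G$-spaces are second countable, locally compact and Hausdorff. For $G$-$\cs$-algebras $A$ and $B$, the algebra $A\otimes B$ is the quotient of $A\otimes_{\max}B$ by the closed span of the elements $fa\otimes b-a\otimes fb$ with $f\in C_0(X)$, equipped with the diagonal action. The functor $A\otimes-$ descends to a triangulated functor on $\KK^G$, and the functors $\K_*(G\ltimes-)$ and $\K_*(G\ltimes_r-)$ are homological. All three preserve countable direct sums \cite{LeGall99,BP24}. We abbreviate completely positive contractive to c.p.c.

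A $G$-$\cs$-algebra is \emph{weakly contractible} if it restricts to a zero object of $\KK^H$ for every proper open subgroupoid $H\subseteq G$. Let $\fk N_G\subseteq\KK^G$ consist of these algebras, and let $\fk P_G$ be the smallest triangulated subcategory which contains the proper $G$-$\cs$-algebras and is closed under countable direct sums. The following description of assembly is due to Meyer and Nest \cite{MN06} for groups and to B\"onicke and Proietti for \'etale groupoids.

\begin{thm}[Theorems B and C in \cite{BP24}]\label{BP}
Every $G$-$\cs$-algebra $A$ fits into an exact triangle $P_A\to A\to N_A\to\Sigma P_A$ with $P_A\in\fk P_G$ and $N_A\in\fk N_G$. This triangle is unique up to isomorphism and natural in $A$, and the map $\K_*(G\ltimes_r P_A)\to\K_*(G\ltimes_r A)$ is naturally isomorphic to $\mu_{G,A}$.
\end{thm}

Thus $G$ satisfies the conjecture with coefficients exactly when $\K_*(G\ltimes_r-)$ vanishes on $\fk N_G$. Both subcategories are stable under tensoring with arbitrary $G$-$\cs$-algebras. Writing $N=N_{C_0(X)}$, we therefore have $N_A\cong A\otimes N$, and
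\begin{equation}\label{obstruction}
\mu_{G,A}\text{ is bijective}\iff \K_*(G\ltimes_r(A\otimes N))=0 .
\end{equation}
The full and reduced crossed products of a proper algebra coincide, so $\lambda_A$ is bijective for $A\in\fk P_G$. To recognise weakly contractible algebras we use Miller's condition (P).

\begin{prop}[Section 3 of \cite{Miller}]\label{condition P}
There is a countable family of proper open subgroupoids of $G$ such that every finite subgroup of an isotropy group lies in some member. For any such family, a $G$-$\cs$-algebra is weakly contractible if it restricts to a zero object over each member.
\end{prop}

If $Z$ is a $G$-space, then a $G\ltimes Z$-$\cs$-algebra is also a $G$-$\cs$-algebra, with the same full and reduced crossed products. The pullback of a $G$-$\cs$-algebra $A$ to $G\ltimes Z$ is $A\otimes C_0(Z)$. Both operations define functors between the Kasparov categories.

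\begin{lem}\label{transformation lemma}
Let $Z$ be a $G$-space.
\begin{enumerate}[label=(\roman*)]
\item If $G$ satisfies the Baum--Connes conjecture with coefficients, then so does $G\ltimes Z$.
\item If $G\ltimes Z$ satisfies the Baum--Connes conjecture with coefficients, then $\K_*(G\ltimes_r(A\otimes C_0(Z)))=0$ for every $A\in\fk N_G$.
\end{enumerate}
\begin{proof}
Let $q\colon Z\to X$ be the anchor map. A proper open subgroupoid $H\subseteq G$ gives a proper open subgroupoid $H_Z=H\ltimes q^{-1}(H^0)$ of $G\ltimes Z$. An algebra which is zero in $\KK^{H_Z}$ is zero in $\KK^H$. Hence every object of $\fk N_{G\ltimes Z}$ lies in $\fk N_G$, which proves (i).

As $H$ runs through a family as in Proposition \ref{condition P}, the groupoids $H_Z$ form such a family for $G\ltimes Z$. For $A\in\fk N_G$, the restriction of $A\otimes C_0(Z)$ to $H_Z$ is pulled back from a zero object of $\KK^H$. Therefore $A\otimes C_0(Z)\in\fk N_{G\ltimes Z}$, which proves (ii).
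\end{proof}
\end{lem}

We call a $G$-space $Y$ \emph{fibrewise compact} if its anchor map is proper and surjective, so that $C_0(X)\subseteq C_0(Y)$. Let $\Prob(Y)$ be the set of Radon probability measures on $Y$ which are supported in a single fibre, with the weak$^*$ topology. Together with $0$, these measures form the weak$^*$ compact set of positive contractive functionals on $C_0(Y)$ which are multiplicative on $C_0(X)$. It follows that $\Prob(Y)$ is again a fibrewise compact $G$-space.

\begin{defn}
The groupoid $G$ satisfies the \emph{Baum--Connes conjecture at infinity} if there is a fibrewise compact $G$-space $Y$ such that $G\ltimes\Prob(Y)$ satisfies the Baum--Connes conjecture with coefficients.
\end{defn}

\begin{example}\label{at infinity example}
Tu \cite{Tu99} proved the conjecture with coefficients for amenable groupoids, and more generally for groupoids admitting a proper continuous function of negative type.

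Suppose that $G$ is amenable at infinity, so that $G\ltimes Y$ is amenable for some fibrewise compact $Y$. Given an approximate invariant mean $(h_i)$ for $G\ltimes Y$, the functions $(g,\nu)\mapsto\int h_i(g,y)\,d\nu(y)$ form one for $G\ltimes\Prob(Y)$. Hence $G$ satisfies the conjecture at infinity, as witnessed by the same $Y$.

Suppose instead that $G$ is a countable group which coarsely embeds into Hilbert space. Then $G\ltimes Y$ has a proper continuous function of negative type for some compact metrisable $Y$ \cite[Theorem 5.4]{STY02}. As in the proof of \cite[Theorem 6.1]{STY02}, integration gives such a function on $G\ltimes\Prob(Y)$. Again $G$ satisfies the conjecture at infinity.
\end{example}

\section{The K-theory of a universal completely positive map}

No groupoids appear in this section, and the $\cs$-algebras need not be separable.

\begin{defn}
Let $B\subseteq D$ be $\cs$-algebras. We write $\iota\colon D\to U(B,D)$ for the universal c.p.c.\ map which is multiplicative on $B$. That is, $\iota(D)$ generates $U(B,D)$, and every c.p.c.\ map $D\to C$ which is multiplicative on $B$ has the form $\sigma\circ\iota$ for a $*$-homomorphism $\sigma\colon U(B,D)\to C$.
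\end{defn}

One constructs $\iota$ as the direct sum of all such maps on a sufficiently large Hilbert space. Since $B$ lies in the multiplicative domain of $\iota$, we have $\iota(bd)=\iota(b)\iota(d)$ and $\iota(db)=\iota(d)\iota(b)$ for $b\in B$ and $d\in D$ \cite[Proposition 1.5.7]{BO08}. The identity map of $D$ induces a left inverse $U(B,D)\to D$ of $\iota$. Hence $\iota$ is completely isometric, and we identify $B$ with $\iota(B)$.

In the next two lemmas $D$ is unital, $B$ contains its unit, and $U=U(B,D)$. Then $U$ and $\iota$ are unital. We use the same symbol for a map and its matrix amplifications, and $a>0$ means that $a$ is positive and invertible.

\begin{lem}[Separation]\label{separation}
Let $m\in M_n(D)$ and suppose that $\iota(m)$ is invertible in $M_n(U)$. Then there is $b\in M_n(B)$ with $\re(bm)>0$.
\begin{proof}
Suppose not. Then the real subspace $\{\re(bm)\mid b\in M_n(B)\}$ of the self-adjoint part of $M_n(D)$ misses the open convex cone of positive invertible elements. By the Hahn--Banach theorem, some state $\omega$ on $M_n(D)$ vanishes on this subspace. Replacing $b$ by $ib$, we see that $\omega(bm)=0$ for all $b\in M_n(B)$.

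The GNS representation of $\omega$ is the amplification of a unital representation $\pi$ of $D$ on a Hilbert space $H$. Let $\xi=(\xi_1,\dots,\xi_n)\in H^n$ be its cyclic vector. Let $L\subseteq H$ be the closed span of the sets $\pi(B)\xi_i$, and let $e$ be the projection onto $L$. Then $L^n$ is the closure of $\pi(M_n(B))\xi$, and it contains $\xi$. For each $b\in M_n(B)$,
\[ \langle\pi(m)\xi,\pi(b^*)\xi\rangle=\omega(bm)=0, \]
so $\pi(m)\xi$ is orthogonal to $L^n$.

The compression $\psi(d)=e\pi(d)|_L$ is unital and completely positive. It is multiplicative on $B$ because $L$ reduces $\pi(B)$. Therefore $\psi=\sigma\circ\iota$ for a unital representation $\sigma$ of $U$ on $L$. But $\sigma(\iota(m))\xi=\psi(m)\xi=0$, which contradicts the invertibility of $\iota(m)$.
\end{proof}
\end{lem}

\begin{lem}[Linearisation]\label{linearisation}
Let $T$ be a compact metric space, let $T_0\subseteq T$ be closed, and let $u\colon T\to\GL_n(U)$ be continuous with $u(T_0)\subseteq\GL_n(B)$. Then there are $l\geq0$ and a continuous map $m\colon T\to M_{n+l}(D)$ such that $u\oplus1_l$ is homotopic to $\iota\circ m$ in $\GL_{n+l}(U)$, relative to $T_0$.
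\begin{proof}
Extend $u|_{T_0}$ to a continuous map $a\colon T\to M_n(B)$. By a \emph{monomial of length} $d\geq1$ we mean a product of $d$ elements of $C_0(T\setminus T_0,M_n(\iota(D)))$. The self-adjoint subspace $\iota(D)$ generates $U$, so the monomials span a dense subspace of $C_0(T\setminus T_0,M_n(U))$. After a small linear homotopy, we may therefore assume that $u$ is the sum of $a$ and finitely many monomials, of lengths $d_1,\dots,d_k$.

We use induction on $\sum_i(d_i-1)$. If this number is zero there is nothing to prove. Otherwise one of the monomials is $yw$, where $y$ has length $1$ and $w$ is a monomial. Write $u=v+yw$. The invertible matrices
\[
\begin{pmatrix}1&-sy\\0&1\end{pmatrix}
\begin{pmatrix}u&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\sw&1\end{pmatrix}
=\begin{pmatrix}u-s^2yw&-sy\\sw&1\end{pmatrix},\qquad 0\leq s\leq1,
\]
form a homotopy relative to $T_0$ from $u\oplus1_n$ to $\left(\begin{smallmatrix}v&-y\\w&1\end{smallmatrix}\right)$. This last matrix is the sum of $a\oplus1_n$ and finitely many monomials of size $2n$, and $\sum_i(d_i-1)$ has dropped by one.
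\end{proof}
\end{lem}

\begin{thm}\label{cover theorem}
For any $\cs$-algebras $B\subseteq D$, the inclusion $B\to U(B,D)$ induces an isomorphism in K-theory.
\begin{proof}
A c.p.c.\ map extends to a unital completely positive map of unitisations \cite[Section 2.2]{BO08}, so $U(B^+,D^+)=U(B,D)^+$. We may thus work in the unital setting above.

We claim that, after stabilisation, every $u$ as in Lemma \ref{linearisation} is homotopic relative to $T_0$ to a map into $\GL_n(B)$. By that lemma we may assume that $u=\iota\circ m$, where $m\colon T\to M_n(D)$ is continuous and agrees with $u$ on $T_0$. For $t\in T$ the set
\[ C_t=\{b\in M_n(B)\mid\re(bm(t))>0\} \]
is convex, and it is non-empty by Lemma \ref{separation}. The condition $b\in C_t$ is open in $(b,t)$. Each point outside $T_0$ therefore has a neighbourhood, disjoint from $T_0$, on which $t\mapsto C_t$ has a constant selection. On a neighbourhood of $T_0$, a selection is given by any continuous $M_n(B)$-valued extension of $m^{-1}|_{T_0}$. A partition of unity combines these into a continuous map $b\colon T\to M_n(B)$ with $b(t)\in C_t$ for all $t$, and with $b=m^{-1}$ on $T_0$.

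Now $\re(bu)=\iota(\re(bm))>0$, and an element whose real part is positive and invertible is itself invertible. Hence $b(t)$ is invertible in $M_n(U)$, and so in $M_n(B)$. For the same reason
\[ (1-s)u+sb^{-1}=b^{-1}\bigl((1-s)bu+s1\bigr) \]
is invertible for $0\leq s\leq1$. This is a homotopy relative to $T_0$ from $u$ to $b^{-1}$, which proves the claim.

Take $T=[0,1]^k$ and $T_0=\partial T$ for $k=0,1,2$. The claim shows that $\varinjlim_n\pi_i(\GL_n(B))\to\varinjlim_n\pi_i(\GL_n(U))$ is surjective and injective for $i=0,1$. These are the maps on $\K_1$ and, by Bott periodicity, on $\K_0$.
\end{proof}
\end{thm}

\section{Reduced K-theory as the K-theory of a full crossed product}

Fix a fibrewise compact $G$-space $Y$ and set
\[ R=U(C_0(X),C_0(Y)). \]
The bimodule property of $\iota\colon C_0(Y)\to R$ shows that $C_0(X)$ is central and non-degenerate in $R$. Thus $R$ is a separable $C_0(X)$-algebra. A c.p.c.\ map on $C_0(Y)$ which restricts to evaluation at $x$ on $C_0(X)$ factors through $C(Y_x)$, so the fibre of $R$ at $x$ is $U(\mathbb C,C(Y_x))$. Each $g\in G$ therefore induces an isomorphism $R_{s(g)}\to R_{r(g)}$. Over an open bisection, these isomorphisms carry the generating sections $\iota(f)$ to sections of the same form, so they define a continuous action of $G$. The map $\iota$ is then $C_0(X)$-linear and equivariant. For every $G$-$\cs$-algebra $A$ we obtain canonical equivariant $*$-homomorphisms $A\to A\otimes C_0(Y)$ and $A\to A\otimes R$.

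We describe full crossed products in terms of open bisections. For open $V\subseteq X$ let $A_V=C_0(V)A$. An open bisection $S\subseteq G$ induces an isomorphism $\alpha_S\colon A_{s(S)}\to A_{r(S)}$, and each $a\in A_{r(S)}$ gives an element $a\delta_S\in G\ltimes A$ supported on $S$. A \emph{covariant representation} $(\pi,v)$ consists of a non-degenerate representation $\pi$ of $A$ on a Hilbert space $H$ and a multiplicative assignment $S\mapsto v_S$ of partial isometries. We require $v_S$ to have initial space $\pi(A_{s(S)})H$ and final space $\pi(A_{r(S)})H$, and to satisfy $v_S\pi(a)v_S^*=\pi(\alpha_S(a))$ for $a\in A_{s(S)}$. The non-degenerate representations of $G\ltimes A$ are exactly the maps $a\delta_S\mapsto\pi(a)v_S$ for covariant representations $(\pi,v)$ \cite[Theorem 7.2]{QS99}.

\begin{prop}\label{identification}
Let $A$ be a $G$-$\cs$-algebra, let $D=G\ltimes(A\otimes C_0(Y))$ and let $B\subseteq D$ be the image of $G\ltimes A$. Then there is an isomorphism
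\[ U(B,D)\cong G\ltimes(A\otimes R) \]
compatible with the canonical maps from $G\ltimes A$.
\begin{proof}
Write $C=A\otimes C_0(Y)$. Maximal tensor products of c.p.c.\ maps are c.p.c.\ \cite[Theorem 3.5.3]{BO08}, and $C_0(X)$-linear maps respect the balancing relations. We therefore have an equivariant c.p.c.\ map $\id\otimes\iota\colon C\to A\otimes R$. We first show that
\[ \Phi\colon D\to G\ltimes(A\otimes R),\qquad \Phi(c\delta_S)=(\id\otimes\iota)(c)\delta_S \]
is a well-defined c.p.c.\ map.

Let $(\pi,v)$ be a covariant representation on $H$ which is faithful on $G\ltimes(A\otimes R)$. Let $\theta=\pi\circ(\id\otimes\iota)$, with minimal Stinespring dilation $\theta=W^*\rho(\cdot)W$ on $H'$. For $c\in C_{s(S)}$ and $\xi\in H$ put
\[ v'_S\,\rho(c)W\xi=\rho(\alpha_S(c))Wv_S\xi . \]
This formula preserves inner products, because $v_S^*\theta(\alpha_S(c))v_S=\theta(c)$ for $c\in C_{s(S)}$. It therefore defines a partial isometry from $\rho(C_{s(S)})H'$ onto $\rho(C_{r(S)})H'$ which implements $\alpha_S$. The operators $v'_Sv'_T$ and $v'_{ST}$ have the same initial space and agree on it, so $(\rho,v')$ is covariant. For $c\in C_{r(S)}$ we have
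\[ W^*\rho(c)v'_SW=W^*v'_S\rho(\alpha_S^{-1}(c))W=\theta(c)v_S . \]
Hence $\Phi$ is a compression of a representation of $D$, and so it is c.p.c. It is multiplicative on $B$, and its image generates $G\ltimes(A\otimes R)$.

It remains to check the universal property. Let $\psi\colon D\to\mathcal B(H)$ be c.p.c.\ and multiplicative on $B$. As $B$ contains an approximate unit for $D$, we may assume that $\psi|_B$ is non-degenerate. By Stinespring's theorem, $\psi$ is the compression to $H$ of the representation of $D$ given by a covariant representation $(\rho,v')$ on a Hilbert space $H'\supseteq H$. Since $\psi$ is multiplicative on $B$, the projection $e$ onto $H$ commutes with the image of $B$.

The representation $\rho$ is given by commuting non-degenerate representations $\rho_A$ of $A$ and $\rho_Y$ of $C_0(Y)$. The operators $\rho_A(a)$ and $v'_S$, and $\rho_Y(f)$ for $f\in C_0(X)$, lie in the strong closure of the image of $B$. They therefore commute with $e$. Put
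\[ \pi(a)=\rho_A(a)|_H,\qquad v_S=v'_S|_H,\qquad \phi(f)=e\rho_Y(f)|_H\quad(f\in C_0(Y)). \]
The c.p.c.\ map $\phi$ commutes with $\pi(A)$, and on $C_0(X)$ it is the representation determined by $\pi$. Hence $\pi$ and $\phi$ define a representation $\tilde\pi$ of $A\otimes R$. Compressing the covariance relation for $\rho_Y$ gives $v_S\phi(f)v_S^*=\phi(\alpha_S(f))$ for $f\in C_0(Y)_{s(S)}$. The elements $a\otimes\iota(f_1)\cdots\iota(f_k)$ with $a\in A_{s(S)}$ and $f_i\in C_0(Y)_{s(S)}$ span a dense subspace of $(A\otimes R)_{s(S)}$, so $(\tilde\pi,v)$ is covariant. The resulting representation $\sigma$ of $G\ltimes(A\otimes R)$ satisfies
\[ \sigma\bigl(\Phi((a\otimes f)\delta_S)\bigr)=\pi(a)\phi(f)v_S=e\rho(a\otimes f)v'_S|_H=\psi((a\otimes f)\delta_S). \]
Thus $\psi=\sigma\circ\Phi$.
\end{proof}
\end{prop}

\begin{cor}\label{representability}
Let $A$ be a $G$-$\cs$-algebra.
\begin{enumerate}[label=(\roman*)]
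\item The kernel of $\K_*(G\ltimes A)\to\K_*(G\ltimes(A\otimes R))$ is contained in $\ker\lambda_A$.
\item If $G\ltimes Y$ is amenable, then $G\ltimes A\to G\ltimes(A\otimes R)$ factors through a natural $*$-homomorphism
\[ \kappa_A\colon G\ltimes_r A\to G\ltimes(A\otimes R) \]
which induces an isomorphism in K-theory.
\end{enumerate}
\begin{proof}
Let $B\subseteq D$ be as in Proposition \ref{identification}. By that proposition and Theorem \ref{cover theorem}, the map $G\ltimes A\to G\ltimes(A\otimes R)$ is the quotient map onto $B$ followed by a map which is an isomorphism in K-theory. The map $A\to A\otimes C_0(Y)$ is injective on each fibre, so $G\ltimes_r A$ embeds in $G\ltimes_r(A\otimes C_0(Y))$. The regular representation of $D$ therefore restricts to a surjection $B\to G\ltimes_r A$, and this proves (i). If $G\ltimes Y$ is amenable, the regular representation of $D$ is faithful \cite[Section 6.1]{ADR00}. Then $B=G\ltimes_r A$, which proves (ii).
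\end{proof}
\end{cor}

\section{A law of large numbers}

We keep $Y$ and $R$ as above and write $Z=\Prob(Y)$. Taking the empirical measure $\frac1n\sum_i\delta_{y_i}$ of a tuple $(y_1,\dots,y_n)$ defines a proper equivariant map $Y\times_X\dots\times_XY\to Z$. Pulling back along it gives the first arrow in
\[ \beta_n\colon\ C_0(Z)\longrightarrow C_0(Y)^{\otimes n}\xrightarrow{\ \iota^{\otimes n}\ }R^{\otimes n}. \]
The maps $\beta_n$ are c.p.c., $C_0(X)$-linear and equivariant, and they restrict to the identity on $C_0(X)$.

\begin{lem}\label{LLN}
For all $h,h'\in C_0(Z)$ we have $\|\beta_n(hh')-\beta_n(h)\beta_n(h')\|\to0$.
\begin{proof}
For real-valued $f\in C_0(Y)$ define $\hat f\in C_0(Z)$ by $\hat f(\nu)=\int f\,d\nu$. Write $a^{(i)}$ for the copy of $a\in R$ in the $i$th factor of $R^{\otimes n}$. Then
\[
\beta_n(\hat f)=\frac1n\sum_i\iota(f)^{(i)},\qquad
\beta_n(\hat f^2)=\frac1{n^2}\sum_{i\neq j}\iota(f)^{(i)}\iota(f)^{(j)}+\frac1{n^2}\sum_i\iota(f^2)^{(i)} .
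\]
It follows that
\[
\|\beta_n(\hat f^2)-\beta_n(\hat f)^2\|=\frac1{n^2}\Bigl\|\sum_i\bigl(\iota(f^2)-\iota(f)^2\bigr)^{(i)}\Bigr\|\leq\frac{\|f\|^2}{n}.
\]
Hence $\hat f$ lies in the multiplicative domain of the c.p.c.\ map
\[ (\beta_n)_n\colon C_0(Z)\to\prod_nR^{\otimes n}\Big/\bigoplus_nR^{\otimes n}. \]
The functions $\hat f$ separate the points of $Z$ and have no common zero, so they generate $C_0(Z)$.
\end{proof}
\end{lem}

\begin{prop}\label{dying}
Let $A$ be a $G$-$\cs$-algebra and suppose that $x\in\K_*(G\ltimes_r A)$ maps to zero in $\K_*(G\ltimes_r(A\otimes C_0(Z)))$. Then $x$ maps to zero in $\K_*(G\ltimes_r(A\otimes R^{\otimes n}))$ for all sufficiently large $n$.
\begin{proof}
Write $B_n=G\ltimes_r(A\otimes R^{\otimes n})$ and $\theta_n=\id_A\otimes\beta_n$. The regular representation at a unit represents a compactly supported section by a matrix with entries in the fibre at that unit. An equivariant $C_0(X)$-linear c.p.c.\ map acts entrywise on these matrices. Hence $c\delta_S\mapsto\theta_n(c)\delta_S$ extends to a c.p.c.\ map of reduced crossed products. Together these maps give
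\[ \Theta\colon G\ltimes_r(A\otimes C_0(Z))\to\prod_nB_n\Big/\bigoplus_nB_n . \]
By Lemma \ref{LLN}, the contractions $\theta_n$ are asymptotically multiplicative on elementary tensors, and hence on all of $A\otimes C_0(Z)$. They are equivariant, and we have $\|c\delta_S\|=\|c\|$ and $(c\delta_S)(c'\delta_T)=\alpha_S(\alpha_S^{-1}(c)c')\delta_{ST}$. It follows that $\Theta$ is a $*$-homomorphism.

The restriction of $\Theta$ to $G\ltimes_r A$ lifts to the $*$-homomorphism $\eta\colon G\ltimes_r A\to\prod_nB_n$ whose components are the canonical maps. By hypothesis $\eta_*(x)$ vanishes in the K-theory of the quotient. It therefore comes from $\K_*(\bigoplus_nB_n)=\bigoplus_n\K_*(B_n)$, and all but finitely many of its components are zero.
\end{proof}
\end{prop}

Combining this with Lemma \ref{transformation lemma}(ii) gives:

\begin{cor}\label{contractible dies}
Suppose that $G\ltimes\Prob(Y)$ satisfies the Baum--Connes conjecture with coefficients and let $A\in\fk N_G$. Then every element of $\K_*(G\ltimes_r A)$ maps to zero in $\K_*(G\ltimes_r(A\otimes R^{\otimes n}))$ for some $n$.
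\end{cor}

We can now identify the limit in Theorem \ref{thmB}.

\begin{thm}\label{tower}
Suppose that $G\ltimes Y$ is amenable. For every $G$-$\cs$-algebra $A$, the composition
\[
\Ktop_*(G;A)\xrightarrow{\ \mu_{G,A}\ }\K_*(G\ltimes_r A)\xrightarrow{\ (\kappa_A)_*\ }\varinjlim_n\K_*(G\ltimes(A\otimes R^{\otimes n}))
\]
is an isomorphism.
\begin{proof}
Write $F(A)$ for the direct limit, so that $F$ is a homological functor on $\KK^G$. By Corollary \ref{representability}(ii), the $n$th connecting map factors as
\begin{equation}\label{interlacing}
\K_*(G\ltimes(A\otimes R^{\otimes n}))\xrightarrow{\ \lambda\ }\K_*(G\ltimes_r(A\otimes R^{\otimes n}))\xrightarrow{\ \cong\ }\K_*(G\ltimes(A\otimes R^{\otimes (n+1)})).
\end{equation}
In particular, $F(A)$ is also the direct limit of the groups $\K_*(G\ltimes_r(A\otimes R^{\otimes n}))$ under the canonical maps. The second arrow in the statement is the map into this limit from the term $n=0$, which is natural on $\KK^G$.

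If $A\in\fk N_G$, then each $A\otimes R^{\otimes n}$ lies in $\fk N_G$. Example \ref{at infinity example} and Corollary \ref{contractible dies} then give $F(A)=0$. If $A\in\fk P_G$, then each $A\otimes R^{\otimes n}$ lies in $\fk P_G$. All maps in \eqref{interlacing} are then bijective, and so is $\K_*(G\ltimes_r A)\to F(A)$. For general $A$, Theorem \ref{BP} identifies the composition in the statement with
\[ \K_*(G\ltimes_r P_A)\to F(P_A)\to F(A). \]
The first map is bijective because $P_A\in\fk P_G$, and the second because $F(N_A)=0$.
\end{proof}
\end{thm}

In particular, the assembly map is split injective whenever $G$ is amenable at infinity. The continuous section of $Y\to X$ which strong amenability at infinity provides in \cite{BP24,Mao26} is not needed.

\section{The lifting criterion}

Let $Y$ again be an arbitrary fibrewise compact $G$-space, and let $J$ be the mapping cone of the inclusion $C_0(X)\subseteq R$. For each $G$-$\cs$-algebra $A$, the algebra $A\otimes J$ is the mapping cone of $A\to A\otimes R$.

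\begin{prop}\label{injectivity step}
If $\lambda_{A\otimes J}$ is surjective, then $\K_*(G\ltimes_r A)\to\K_*(G\ltimes_r(A\otimes R))$ is injective.
\begin{proof}
The mapping cone triangle gives a commutative diagram with exact rows:
\[
\begin{array}{ccccc}
\K_*(G\ltimes(A\otimes J))&\longrightarrow&\K_*(G\ltimes A)&\longrightarrow&\K_*(G\ltimes(A\otimes R))\\[3pt]
\big\downarrow{\scriptstyle\lambda_{A\otimes J}}&&\big\downarrow{\scriptstyle\lambda_A}&&\big\downarrow{\scriptstyle\lambda_{A\otimes R}}\\[3pt]
\K_*(G\ltimes_r(A\otimes J))&\longrightarrow&\K_*(G\ltimes_r A)&\longrightarrow&\K_*(G\ltimes_r(A\otimes R))
\end{array}
\]
Suppose that $x\in\K_*(G\ltimes_r A)$ maps to zero. Then $x$ comes from the lower left group, and hence from an element $y$ of the upper left group. Let $\tilde x\in\K_*(G\ltimes A)$ be the image of $y$. It satisfies $\lambda_A(\tilde x)=x$, and it maps to zero in $\K_*(G\ltimes(A\otimes R))$. Corollary \ref{representability}(i) now gives $x=0$.
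\end{proof}
\end{prop}

This yields a criterion for one coefficient algebra at a time. With $N$ as in \eqref{obstruction}, put
\[ Q=\bigoplus_{n\geq0}N\otimes R^{\otimes n}\otimes J. \]

\begin{prop}\label{local criterion}
Suppose that $G\ltimes\Prob(Y)$ satisfies the Baum--Connes conjecture with coefficients. If $\lambda_{A\otimes Q}$ is surjective, then $\mu_{G,A}$ is bijective.
\begin{proof}
Let $A_n=A\otimes N\otimes R^{\otimes n}$. The hypothesis says that each $\lambda_{A_n\otimes J}$ is surjective. By Proposition \ref{injectivity step}, all maps in the sequence
\[ \K_*(G\ltimes_r A_0)\to\K_*(G\ltimes_r A_1)\to\K_*(G\ltimes_r A_2)\to\cdots \]
are injective. On the other hand $A_0\in\fk N_G$, so every element of the first group eventually maps to zero by Corollary \ref{contractible dies}. The first group is therefore zero, and we conclude by \eqref{obstruction}.
\end{proof}
\end{prop}

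In view of Example \ref{at infinity example}, the next result contains Theorem \ref{thmA}.

\begin{thm}\label{criterion}
A second countable Hausdorff \'etale groupoid satisfies the Baum--Connes conjecture with coefficients if and only if it satisfies the Baum--Connes conjecture at infinity and has the K-lifting property.
\begin{proof}
The two conditions are sufficient by Proposition \ref{local criterion}. The first is necessary by Lemma \ref{transformation lemma}(i), and the second because $\mu_{G,A}$ factors through $\lambda_A$.
\end{proof}
\end{thm}

\begin{cor}\label{dichotomy}
Suppose that $G\ltimes Y$ is amenable. Then the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $G$ satisfies the Baum--Connes conjecture with coefficients.
\item $G$ has the K-lifting property.
\item For every $A$ with $\K_*(G\ltimes_r A)\neq0$, the map $\lambda_A$ is non-zero.
\item For every $A$, the map $\lambda_{A\otimes R}$ is injective.
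\end{enumerate}
\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii). For the next implication we show that $\lambda_{A\otimes J}=0$ for every $A$. Let $I$ be the kernel of $G\ltimes A\to G\ltimes_r A$. The algebra $G\ltimes(A\otimes J)$ is the mapping cone of $G\ltimes A\to G\ltimes(A\otimes R)$, so there is an extension
\[ 0\to I\to G\ltimes(A\otimes J)\to\Cone(\kappa_A)\to0, \]
in which $a\in I$ is sent to $(a,0)$. The quotient has trivial K-theory by Corollary \ref{representability}(ii). Hence every class in $\K_*(G\ltimes(A\otimes J))$ comes from $I$. But $I$ maps to zero in
\[ G\ltimes_r(A\otimes J)\subseteq(G\ltimes_r A)\oplus C_0\bigl((0,1],G\ltimes_r(A\otimes R)\bigr), \]
so $\lambda_{A\otimes J}=0$. Under (iii), the target of $\lambda_{A\otimes J}$ must then vanish for every $A$. Thus every $\lambda_{A\otimes Q}$ is surjective, and (i) follows from Proposition \ref{local criterion}.

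By Theorem \ref{tower}, condition (i) holds exactly when $\K_*(G\ltimes(A\otimes R))$ injects into the direct limit for every $A$. By \eqref{interlacing}, this is equivalent to (iv).
\end{proof}
\end{cor}

\begin{rmk}\label{what is left}
Condition (iv) shows where our method stops. The proof of Lemma \ref{separation} compresses a representation to a subspace that is invariant only under $B$. This produces a representation of the full crossed product $G\ltimes(A\otimes R)$, which need not factor through $G\ltimes_r(A\otimes R)$. An analogue of Theorem \ref{cover theorem} for these reduced quotients would prove the conjecture for all groupoids that are amenable at infinity.
\end{rmk}

\section{The K\"unneth formula and the range of the trace}

A $\cs$-algebra $B$ satisfies the \emph{K\"unneth formula} if for all separable $\cs$-algebras $C$ there is a natural exact sequence
\[ 0\to\K_*(C)\otimes_{\mathbb Z}\K_*(B)\to\K_*(C\otimes_{\min}B)\to\mathrm{Tor}(\K_*(C),\K_*(B))\to0 . \]
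We use only the following consequence: if a $*$-homomorphism $\varphi$ of separable $\cs$-algebras induces an isomorphism in K-theory, then so does $\varphi\otimes_{\min}\id_B$.

Let $\Gamma$ be a countable group and let $\tau$ be the canonical trace on $C^*_r(\Gamma)$. An invariant tracial state $\sigma$ on a $\Gamma$-$\cs$-algebra $A$ induces a tracial state $\hat\sigma(\sum_ga_g\delta_g)=\sigma(a_1)$ on $\Gamma\ltimes_r A$. The proof below uses the invariance of $\hat\sigma$ under the dual coaction. The same invariance underlies the localised conjecture of Antonini, Azzali and Skandalis \cite{AAS20}.

\begin{thm}\label{trace theorem}
Let $\Gamma$ be a countable exact group such that $C^*_r(\Gamma)$ satisfies the K\"unneth formula. Let $A$ be a $\Gamma$-$\cs$-algebra and let $x\in\K_0(\Gamma\ltimes_r A)$. Then there is $y\in\Ktop_0(\Gamma;A)$ such that
\[ \hat\sigma_*(x)=\hat\sigma_*(\mu_{\Gamma,A}(y)) \]
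for every invariant tracial state $\sigma$ on $A$.
\begin{proof}
By exactness, $\Gamma$ acts amenably on a compact metrisable space $Y$ \cite{Oza00}. Let $R$ be the associated algebra, and write $B=C^*_r(\Gamma)$, $U=\Gamma\ltimes R$ and $C=\Gamma\ltimes_r A$. For any separable $\cs$-algebra $E$ with the trivial action, Corollary \ref{representability}(ii) gives a $*$-homomorphism
\[ \kappa_E\colon E\otimes_{\min}B\to E\otimes_{\max}U,\qquad e\otimes\delta_g\mapsto e\otimes\delta_g, \]
which is an isomorphism in K-theory.

Set $C_0=E_0=C$, and recursively $C_{n+1}=C_n\otimes_{\min}B$ and $E_{n+1}=E_n\otimes_{\max}U$. Define $\varphi_n\colon C_n\to E_n$ by $\varphi_0=\id$ and
\[ \varphi_{n+1}=\kappa_{E_n}\circ(\varphi_n\otimes_{\min}\id_B). \]
By induction and the K\"unneth formula, each $\varphi_n$ is an isomorphism in K-theory.

Fell's absorption principle gives $*$-homomorphisms
\[ \Delta_n\colon C\to C_n,\qquad a\delta_g\mapsto a\delta_g\otimes\delta_g\otimes\dots\otimes\delta_g . \]
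The universal property of the full crossed product gives $*$-homomorphisms
\[
\Gamma\ltimes(A\otimes R^{\otimes n})\to E_n,\qquad
(a\otimes r_1\otimes\dots\otimes r_n)\delta_g\mapsto a\delta_g\otimes r_1\delta_g\otimes\dots\otimes r_n\delta_g .
\]
For $n\geq1$, the composition
\[ C\xrightarrow{\ \kappa_A\ }\Gamma\ltimes(A\otimes R)\to\Gamma\ltimes(A\otimes R^{\otimes n})\to E_n \]
equals $\varphi_n\circ\Delta_n$, since the two maps agree on the elements $a\delta_g$.

By Theorem \ref{tower}, there are $y\in\Ktop_0(\Gamma;A)$ and $n\geq1$ such that $z=x-\mu_{\Gamma,A}(y)$ maps to zero in $\K_0(\Gamma\ltimes(A\otimes R^{\otimes n}))$. Then $(\varphi_n\circ\Delta_n)_*(z)=0$, and so $(\Delta_n)_*(z)=0$. The tracial state $\hat\sigma\otimes\tau^{\otimes n}$ on $C_n$ pulls back to $\hat\sigma$ along $\Delta_n$. Hence $\hat\sigma_*(z)=0$.
\end{proof}
\end{thm}

\begin{cor}\label{KK corollary}
Let $\Gamma$ be a countable exact group such that $C^*_r(\Gamma)$ satisfies the K\"unneth formula. Then
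\[ \tau_*\bigl(\K_0(C^*_r(\Gamma))\bigr)\subseteq\mathbb Z\bigl[\,1/|F|\ \big|\ F\leq\Gamma\text{ finite}\,\bigr]. \]
If $\Gamma$ is torsion-free, then $C^*_r(\Gamma)$ has no idempotents other than $0$ and $1$.
\begin{proof}
L\"uck \cite{Luck02} proved that $\tau_*$ maps the image of $\mu_{\Gamma,\mathbb C}$ into this ring. The first claim thus follows from Theorem \ref{trace theorem} with $A=\mathbb C$. If $\Gamma$ is torsion-free, the ring is $\mathbb Z$, and faithfulness of $\tau$ forces every projection in $C^*_r(\Gamma)$ to be $0$ or $1$. Every idempotent is similar to a projection.
\end{proof}
\end{cor}

\end{document}
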